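\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[round]{natbib}
\usepackage[boxruled]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{Belief Propagation from a Random Start on\\ Sparse Stochastic Block Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We analyze belief propagation (BP) on the sparse two-community stochastic block model when no label is revealed and the messages start as independent noise. Decelle, Krzakala, Moore and Zdeborov\'a predicted in 2011 that this algorithm detects the communities down to the Kesten--Stigum bound, and that it does so with the best possible accuracy. Existing proofs concern other algorithms, which either linearize BP or give it an informative initialization. We treat the unmodified iteration, with initial messages of size $n^{-\kappa}$ for any $\kappa>1/2$. Whenever the signal-to-noise ratio $\lambda$ exceeds $1$, BP becomes correlated with the true labels after $(\kappa+\frac12)\log_\lambda n+O(1)$ iterations. If in addition the average degree is large in terms of $\lambda$, or $\lambda$ exceeds an absolute constant, its marginals become Bayes optimal shortly afterwards. The proof shows that the linear phase of BP produces its own side information: the iteration ends up following BP on a tree whose leaf labels are all revealed, but with a tiny weight.
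\end{abstract}

\section{Introduction}

Much of the theory of the sparse stochastic block model (SBM) grew out of predictions about one algorithm. \citet{decelle2011} ran belief propagation from random messages and conjectured that it succeeds exactly above the Kesten--Stigum bound, with an accuracy that no other method improves. For two communities, the threshold and the optimal accuracy have since been confirmed, but by other algorithms. The difficulty with BP itself is that it must run for a number of steps that exceeds the diameter of the graph. Every message then depends on every edge, many times over, and the usual comparison with a tree is unavailable. This paper studies BP in that regime.

Three questions guide the analysis.

\medskip\noindent{\bf Detection Boundary}~~ Does BP from an uninformative start reach the Kesten--Stigum bound, and after how many iterations?

\medskip\noindent{\bf Accuracy}~~ Once the messages are of order one, do they approach the optimal marginals, without a calibration step or a fresh sample of edges?

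\medskip\noindent{\bf Dynamics Beyond the Tree Radius}~~ Is there still a recursion on trees that describes the iterates?

\subsection{Problem Formulation}

The model ${\rm SBM}(n,d,\theta)$ has fixed parameters $d>0$ and $0<|\theta|<1$. The labels $\sigma_u\in\{\pm1\}$, $u\in[n]$, are independent and uniform. Given the labels, each pair $\{u,v\}$ is an edge of $G$ independently with probability $d(1+\theta\sigma_u\sigma_v)/n$. The signal-to-noise ratio is
\[
\lambda:=d\theta^2 .
\]
The algorithm sees $G$ and knows $d$ and $\theta$. It can recover the labels only up to a global sign. When $\lambda\le1$, no estimator is correlated with them \citep{mns2015}, so we assume $\lambda>1$ throughout.

\subsection{Prior Work}

Detection for $\lambda>1$ was proved by \citet{massoulie2014} and \citet{mns2018} by counting paths. The linearization of BP is governed by the non-backtracking matrix \citep{krzakala2013}, whose spectrum was determined by \citet{blm2018}. \citet{abbesandon2018} reached the Kesten--Stigum bound for any number of communities with a linearized variant of BP that corrects for short cycles. \citet{dong2026} recently proved weak recovery for the Bethe Hessian, another linearization.

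Optimal accuracy has been obtained in two stages. \citet{mns2016} delete the neighborhood of a node, run a separate detection algorithm on the rest, and pass its output to BP on the deleted tree. They proved optimality for large $\lambda$. \citet{acgp2021} lowered the required value and \citet{yu2024} removed the condition. Adversarial corruptions are treated by \citet{hopkins2026}. The analysis of BP itself from a random start has remained open; see the discussions in \citet{abbe2018} and \citet{abbesandon2018}.

Two earlier papers handle a random start in other models. The closest is \citet{coja2009}, who start BP from a tiny random perturbation on a class of regular 3-colorable expanders and follow it through its linearization. We use the same plan for the early iterations. In their setting the planted coloring gives exact eigenvectors and is recovered exactly, and neither is true here. \citet{li2023} analyze a rescaled approximate message passing algorithm from a random start in a dense Gaussian model.

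Our starting point is the work of \citet{cai2016} on partially labeled models. They replace the BP update by its linear part, which turns BP into a vote among the revealed labels with weights $\theta^{\rm distance}$. They control this vote by recursions for its mean and moment generating function, and find that it has the same threshold as BP. We apply this idea with no revealed labels. Their weighted vote is the direction in which BP leaves its trivial fixed point, and recursions of their kind carry the messages out of the linear regime. We also borrow the Gaussian approximation for large degrees from \citet{mosselxu2016} and \citet{dam2017}, and the use of the Bhattacharyya coefficient for large $\lambda$ from \citet{acgp2021}.

\subsection{Our Contributions}

Fix $\kappa>1/2$, start BP from independent messages of size $n^{-\kappa}$, and set
\[
T_n:=(\kappa+\tfrac12)\log_\lambda n .
\]

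\noindent{\bf Detection Boundary}~~ For all $d$ and $\theta$ with $\lambda>1$, the marginals of BP are correlated with the labels at an observable time $T_n+O(1)$ (Theorem~\ref{thm:detect}). The running time is $O(n\log n)$.

\medskip\noindent{\bf Accuracy}~~ If $d\ge d_0(\lambda)$, or if $\lambda\ge\lambda_0$, then BP is Bayes optimal at all times between $T_n+\omega(1)$ and $T_n+c\log n$ (Theorem~\ref{thm:opt}). For large degrees this holds at every fixed $\lambda>1$.

\medskip\noindent{\bf Dynamics Beyond the Tree Radius}~~ For all $\lambda>1$, the iterates follow an explicit tree recursion with one random parameter (Theorem~\ref{thm:de}). The messages of this recursion are not likelihood ratios, so the uniqueness theorem of \citet{yu2024} does not apply to it. We prove its convergence directly (Theorem~\ref{thm:tree}).

\medskip
These results fall short of the full prediction in three ways. We do not treat $\kappa\le1/2$, which includes the initial messages of constant size often used in simulations. We do not follow BP beyond time $T_n+c\log n$, so we do not claim convergence to an exact fixed point. When both $d<d_0(\lambda)$ and $\lambda<\lambda_0$, we prove detection and the tree description, but not optimality.

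\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects the tools on trees and non-backtracking walks. Section~\ref{sec:graph} states the main results and reduces BP on the graph to a tree recursion. Section~\ref{sec:tree} studies that recursion. All proofs are in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Broadcasting Trees}

The local limit of the SBM is a Galton--Watson tree with root $\rho$ and ${\sf Poisson}(d)$ offspring. The root label is uniform, and each child has the label of its parent with probability $(1+\theta)/2$. Put
\[
f(x):=\artanh(\theta\tanh x).
\]
Give each node $w$ at depth $k$ the field $\varepsilon\sigma_w$, and give each node above it the sum of $f$ over the fields of its children. Call the resulting root field $Y_k$. The choice $\varepsilon=\infty$ gives a field $Y_k^*$ for which $\tanh Y_k^*$ is the posterior mean of $\sigma_\rho$ given the tree and the labels at depth $k$. We write
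\[
y_k=\sigma_\rho Y_k,\qquad M_k=\tanh y_k,\qquad y_k^*=\sigma_\rho Y_k^*,\qquad M_k^*=\tanh y_k^* .
\]
By the symmetry under flipping all labels, $y_0=\varepsilon$ and
\begin{equation}\label{eq:rec}
y_{k+1}\overset{\rm law}{=}\sum_{i\le{\sf Poisson}(d)}J_i\,f(y_{k,i}),
\end{equation}
where the $J_i$ are signs of mean $\theta$, the $y_{k,i}$ are copies of $y_k$, and all are independent. The pair $(y_k,y_k^*)$ obeys \eqref{eq:rec} jointly. Since $Y_k$ is a function of the data that define $Y_k^*$,
\begin{equation}\label{eq:nishimori}
\E M_k^*=\E (M_k^*)^2,\qquad \E M_k=\E M_kM_k^* .
\end{equation}

By reverse martingale convergence, $M_k^*\to M_\infty^*$ in $L^2$. The limit is the benchmark for the SBM: no estimator correctly labels, up to the global sign, an asymptotic fraction of nodes larger than
\[
p^*:=\mathbb P(M^*_\infty>0)+\tfrac12\mathbb P(M^*_\infty=0)
\]
\citep{mns2016}.

\subsection{Local Tree-like Graphs \& Non-backtracking Walks}

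For vectors indexed by the directed edges of $G$, let $\ip xy=n^{-1}\sum_ex_ey_e$, with norm $\|x\|$, and let $\|x\|_1=n^{-1}\sum_e|x_e|$. Vectors indexed by nodes are normalized in the same way. Define
\[
(Bx)_{u\to v}=\sum_{w\in\partial u\setminus v}x_{w\to u},\qquad (Px)_{u\to v}=x_{v\to u},\qquad \chi_{u\to v}=\sigma_u .
\]
Then $B^{\top}=PBP$. We use the two families of vectors
\[
U_k=d^{-k}B^k\one,\qquad V_k=(d\theta)^{-k}B^k\chi .
\]
Up to normalization, $V_k$ is the weighted vote of \citet{cai2016} among the labels at distance $k$.

Let $K=8d$, $W=\log^2n$ and $R=\lfloor c_0\log n\rfloor$, where $c_0>0$ is so small that $K^R\le n^{1/1000}$. We abbreviate ``with probability tending to one'' to w.h.p.

\begin{lemma}[Local Structure]\label{lem:local}
\begin{enumerate}
\item[(a)] W.h.p., for every $k\le R$, at most $Wd^k$ non-backtracking walks of length $k$ start at any given node.
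\item[(b)] Let $\varphi$ be a function of the labeled $R$-neighborhood of a node, with $|\varphi|\le1$. With probability $1-O(n^{-1/4})$, uniformly in $\varphi$, its average over the nodes is within $n^{-1/8}$ of its mean on the tree.
\item[(c)] W.h.p., for all $j,k<R$ and up to errors $O(n^{-1/10})$,
\begin{gather*}
\ip{PU_j}{U_k}=d,\qquad \ip{PV_j}{V_k}=d\theta,\qquad \ip{PU_j}{V_k}=0,\\
\|U_k-U_{k-1}\|^2=d^{1-k}\ \ (k\ge1),\qquad \|V_k\|^2=d\sum_{i=0}^k\lambda^{-i}.
\end{gather*}
\end{enumerate}
\end{lemma}

The only global fact about $G$ that we need is the following.

\begin{lemma}[\citealp{blm2018}, Proposition 20]\label{lem:blm}
Let $\ell=\lfloor\gamma\log n\rfloor$ with $0<\gamma<c_0$. There is a constant $C$ such that w.h.p.
\[
\|B^\ell x\|\le(\log n)^Cd^{\ell/2}\|x\|\qquad\text{for all $x$ orthogonal to $PB^\ell\one$ and $PB^\ell\chi$.}
\]
\end{lemma}

\subsection{Hyperbolic Functions and Other Notation}

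The function $f$ is odd and $f'(x)=\theta/(1+(1-\theta^2)\sinh^2x)$. Hence
\begin{equation}\label{eq:f}
|f'(x)|\le|\theta|,\qquad |f'(x)-\theta|\le|\theta|\min(x^2,1),\qquad |f(x)-\theta x|\le|\theta||x|^3/3 .
\end{equation}
For a vector or an operator, $O(r)$ denotes a term of norm at most $Cr$. The operator $\ba\otimes\bb$ maps $z$ to $\ip{\bb}{z}\ba$. The letter $Z$ denotes a standard normal variable.

\section{Belief Propagation on the Graph}\label{sec:graph}

\subsection{Transition Threshold and Accuracy}

Algorithm~\ref{alg:bp} is the iteration of \citet{decelle2011} with parallel updates. The scalar $h$ is the usual field that accounts for the absent edges.

\medskip
\begin{algorithm}[H]
\KwData{The graph $G$, the parameters $d,\theta$, and $\kappa>1/2$.}
\KwResult{Marginals $m_u^t\in[-1,1]$ for $t\ge1$.}
Set $h^0=0$ and $x_e^0=n^{-\kappa}\xi_e$, where the $\xi_e$ are i.i.d.\ with a fixed sub-Gaussian law of mean $0$ and variance $1$\;
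\For{$t=0,1,2,\ldots$}{
$X_u^{t+1}=h^t+\sum_{w\in\partial u}f(x^t_{w\to u})$ and $m_u^{t+1}=\tanh X_u^{t+1}$ for each node $u$\;
$x^{t+1}_{u\to v}=X_u^{t+1}-f(x^t_{v\to u})$ for each directed edge $u\to v$\;
$h^{t+1}=-\frac{d\theta}{n}\sum_um_u^{t+1}$\;}
\caption{Belief Propagation from a Random Start}\label{alg:bp}
\end{algorithm}
\medskip

\begin{theorem}[Transition Threshold for BP]\label{thm:detect}
For every $\lambda>1$ there are $c_*,c_1>0$, depending only on $\lambda$, with the following property. Let $\tau$ be the first time at which $\|m^t\|^2\ge c_*$. Then $\tau-T_n$ is bounded in probability, and w.h.p.
\[
\Big|\frac1n\sum_u\sigma_um_u^\tau\Big|\ge c_1 .
\]
\end{theorem}

\begin{theorem}[Optimality of BP]\label{thm:opt}
There are an absolute constant $\lambda_0$ and a function $d_0:(1,\infty)\to(0,\infty)$ such that the following holds if $\lambda\ge\lambda_0$ or $d\ge d_0(\lambda)$. There are $c>0$ and a random sign $S$ such that, for every sequence $\omega_n\to\infty$ and every Lipschitz function $\varphi$,
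\[
\max_{T_n+\omega_n\le t\le T_n+c\log n}\ \Big|\frac1n\sum_u\varphi(S\sigma_um_u^t)-\E\varphi(M^*_\infty)\Big|\longrightarrow0
\quad\text{in probability.}
\]
\end{theorem}

Thus BP does as well as an estimator that is told the true labels far from each node. In particular, label $u$ by the sign of $m_u^t+\eta Z_u$, where independent standard normals $Z_u$ break ties. The fraction of correct labels then tends to $p^*$ as $n\to\infty$ and then $\eta\to0$. The two-stage methods of \citet{mns2016} and \citet{yu2024} reach the same value, but they take the output of another algorithm as their input.

\subsection{Linearized Message Passing}

The state of the algorithm is $z=(x,h)$. We put $\|z\|^2=\|x\|^2+h^2$, $\|z\|_1=\|x\|_1+|h|$ and $\|z\|_\infty=\max(\|x\|_\infty,|h|)$. Let $F$ be one step of BP. Then $F(0)=0$, and the derivative at $0$ is
\[
L(x,h)=\big(\theta Bx+h\one,\ -d\theta(h+\theta\ip{\one}{x})\big).
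\]
Fix $0<\gamma<c_0$ and set
\[
\ell=\lfloor\gamma\log n\rfloor,\qquad N=K^\ell,\qquad \delta=(\log n)^{C_0}\lambda^{-\ell/2},\qquad \ba=(V_\ell,0),\qquad \bb=\Big(\frac{PV_\ell}{d\theta},0\Big),
\]
where $C_0$ is a large constant. Both $N$ and $1/\delta$ grow like small powers of $n$, and $\delta\ge1/N$.

\begin{proposition}[Linear Phase]\label{prop:lin}
W.h.p., $\|L^\ell-\lambda^\ell\,\ba\otimes\bb\|\le\delta\lambda^\ell$.
\end{proposition}

So the field $h$ cancels the leading eigenvector of $B$, and only the weighted vote remains. The next result transfers this to the nonlinear map.

\begin{proposition}[Nonlinear Error]\label{prop:nonlin}
W.h.p., the following bounds hold.
\begin{enumerate}
\item[(i)] $\|DF^\ell(z)-L^\ell\|\le\delta\lambda^\ell$ for all $z$ with $\|z\|\le N^{-20}$.
\item[(ii)] $\|F^\ell(z)-L^\ell z\|\le N^9\|z\|_\infty^3$ for all $z$.
\end{enumerate}
\end{proposition}

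Part (i) asks only that $z$ be small in mean square, and some messages may be of order one. This matters, because we have no entrywise control of the iterates. Large messages occupy a small set of edges, and a vector supported on a small set is nearly orthogonal to the two large singular directions of $B^\ell$. Errors created on that set therefore grow like $\lambda^{\ell/2}$, while the signal grows like $\lambda^\ell$.

\subsection{Density Evolution Beyond the Tree Radius}

\begin{theorem}[Density Evolution from a Random Start]\label{thm:de}
Let $\lambda>1$. There are $c>0$, a random time $t_0$ and a random real number $\varepsilon$, with $\varepsilon\to0$ in probability, such that:
\begin{enumerate}
\item[(i)] $\varepsilon\lambda^{T_n-t_0}$ converges in law to $Z/\sqrt{\lambda-1}$;
\item[(ii)] $\max_{t\le t_0}\|m^t\|\to0$ in probability;
\item[(iii)] for every Lipschitz $\varphi$,
\[
\max_{t_0<t\le T_n+c\log n}\ \Big|\frac1n\sum_u\varphi(\sigma_um_u^t)-\E\varphi(M_{t-t_0})\Big|\longrightarrow0\quad\text{in probability,}
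\]
where the expectation is over the tree, with leaf weight $\varepsilon$ held fixed.
\end{enumerate}
\end{theorem}

From time $t_0$ on, BP behaves as though it had been started from the true labels multiplied by $\varepsilon$. The assumption $\kappa>1/2$ enters as follows. The signal starts at size $n^{-\kappa-1/2}$ and grows by $\lambda$ per step, while the noise starts at size $n^{-\kappa}$ and grows by about $\sqrt\lambda$. They meet at size $n^{1/2-\kappa}$, and our proof needs this to be polynomially small.

\section{Trees with Underweighted Labels}\label{sec:tree}

It remains to understand \eqref{eq:rec}. Changing the sign of $\varepsilon$ changes the sign of $y_k$, so we take $\varepsilon>0$. Put $A_k=\varepsilon\lambda^k$.

\subsection{Concentration of Small Messages}

\begin{lemma}[Moments of Small Messages]\label{lem:small}
There are $A_*,C>0$, depending only on $\lambda$, such that $A_k\le A_*$ implies
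\[
\E M_k\ge A_k/2\ge CA_k^2\ge\E M_k^2 .
\]
\end{lemma}

A small posterior mean would have equal first and second moments, as in \eqref{eq:nishimori}. Here the second moment is much smaller than the first, so BP leaves the linear regime badly underconfident.

\subsection{Convergence to the Posterior}

The nonlinear recursion corrects this by itself.

\begin{theorem}[Self-Calibration of BP]\label{thm:tree}
There are an absolute constant $\lambda_0$ and a function $d_0$ such that, if $\lambda\ge\lambda_0$ or $d\ge d_0(\lambda)$, then there are $C,c,\varepsilon_0>0$ with
\[
\E(M_k-M_k^*)^2\le CA_k^{-c}\qquad\text{for all $0<\varepsilon\le\varepsilon_0$ and all $k$.}
\]
\end{theorem}

This is the only place where a restriction beyond $\lambda>1$ is used.

\section{Technical Proofs}\label{sec:proofs}

We prove the graph estimates and Theorem~\ref{thm:de} first, then the results on trees, and finally Theorems~\ref{thm:detect} and~\ref{thm:opt}. In the graph estimates $n$ is large, and constants may depend on $d,\theta,\kappa,\gamma$ and the law of $\xi_e$. We work on the events of Lemmas~\ref{lem:local} and~\ref{lem:blm}.

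\begin{proof}[Proof of Lemma~\ref{lem:local}]
We use two facts from \citet[Lemmas 23, 29 and 30]{blm2018}. First, for a suitable $C$, all spheres of radius $k\le R$ about a given node have at most $Cd^k\log n$ nodes with probability $1-O(n^{-2})$, both in $G$ and on the tree. Second, w.h.p.\ every ball of radius $R$ in $G$ contains at most one cycle. In such a ball, at most two non-backtracking walks of a given length join two given nodes. This proves (a).

For (b), explore the neighborhoods of two fixed nodes. After $s$ nodes have been found, the labeled offspring of the next node is within $O(s/n)$ of the tree law in total variation. The chance that this node closes a cycle or joins the two neighborhoods is also $O(s/n)$. We have $s\le n^{1/100}$ outside an event of probability $O(n^{-2})$. So the neighborhoods can be coupled with two independent trees, with failure probability $O(n^{-1/2})$. The average of $\varphi$ therefore has bias and variance $O(n^{-1/2})$, and Chebyshev's inequality applies.

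For (c), write each inner product as an average over nodes $u$ of a sum over the edges leaving $u$. By (a) and $|\theta|^{-1}<\sqrt d$, these sums are at most $n^{1/500}$ in absolute value. Truncating at this level changes their means on the tree by $O(n^{-1/2})$, so (b) applies. On the tree, $U_k$ and $V_k$ are martingales in $k$. They start from $1$ and from the label of the tail of the edge, and their $k$th increments have second moments $d^{-k}$ and $\lambda^{-k}$. The two sides of an edge are independent given the labels of its endpoints, and those labels have correlation $\theta$. The stated values follow.
\end{proof}

We will often need a crude bound on how perturbations spread.

\begin{lemma}[Crude Propagation Bound]\label{lem:crude}
Let $t<R$ and let $p=(p_x,p_h)$ be a state. For every $z$, the vector $(p_x^t,p_h^t)=DF^t(z)p$ satisfies, entry by entry,
\begin{equation}\label{eq:crude}
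|p_x^t|\le|\theta|^tB^t|p_x|+W^2K^t\|p\|_1\one,\qquad |p_h^t|\le WK^t\|p\|_1 .
\end{equation}
Consequently $F^t$, $L^t$ and the map $z^0\mapsto X^t$ are $W^4K^t$-Lipschitz, both for $\|\cdot\|$ and for $\|\cdot\|_\infty$. For $t\le\ell$ this constant is at most $N^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:f}, $|p_x^{t+1}|\le|\theta|B|p_x^t|+|p_h^t|\one$ and $|p_h^{t+1}|\le d(|p_h^t|+\|p_x^t\|_1)$. The first inequality gives
\[
|p_x^t|\le|\theta|^tB^t|p_x|+\sum_{s<t}|p_h^s|\,B^{t-1-s}\one .
\]
By Lemma~\ref{lem:local}, the row and column sums of $B^k$ are at most $Wd^k$, and $\|B^k\one\|_1\le2d^{k+1}$. Hence
\[
|p_h^{t+1}|\le d\Big(|p_h^t|+Wd^t\|p\|_1+2\sum_{s<t}d^{t-s}|p_h^s|\Big).
\]
Since $K=8d$, induction gives the bound on $p_h^t$, and the bound on $p_x^t$ follows. For the last statements, use $\|B^t\|\le Wd^t$ (Schur's test), $\|p\|_1\le C\|p\|$, the degree bound $Wd$, and $L^t=DF^t(0)$.
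\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lin}]
Let $\|(x,h)\|=1$, and put $\alpha_t=\ip{PU_t}{x}/d$ and $\alpha'=\ip{PV_\ell}{x}/(d\theta)$. By Lemma~\ref{lem:local}(c), the matrix of inner products of $(PU_\ell,PV_\ell)$ with $(\one,\chi)$ is ${\rm diag}(d,d\theta)+O(n^{-1/10})$. Therefore
\[
x=(\alpha_\ell+O(n^{-1/10}))\one+(\alpha'+O(n^{-1/10}))\chi+x',
\]
where $x'=O(1)$ is orthogonal to $PU_\ell$ and $PV_\ell$. Since $\|U_\ell\|,\|V_\ell\|\le C$ and $d^\ell\le n^{1/1000}$, Lemma~\ref{lem:blm} gives
\begin{equation}\label{eq:Bdec}
\theta^\ell B^\ell x=(d\theta)^\ell\alpha_\ell U_\ell+\lambda^\ell\alpha'V_\ell+O\big((\log n)^C\lambda^{\ell/2}\big).
\end{equation}

Write $L^t(x,h)=(x^t,h^t)$ and $h^t=(d\theta)^{t+1}\eta_t$. Then
\begin{equation}\label{eq:xt}
x^t=\theta^tB^tx+(d\theta)^t\sum_{s<t}\eta_sU_{t-1-s}.
\end{equation}
We have $\ip{\one}{B^tx}=d^{t+1}\alpha_t$ and $\ip{\one}{U_k}=d+O(n^{-1/10})$. So the update $h^{t+1}=-d\theta(h^t+\theta\ip{\one}{x^t})$ becomes
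\[
\sum_{s\le t+1}\eta_s=-\alpha_t+O\Big(n^{-1/10}\sum_{s<t}|\eta_s|\Big).
\]
By induction $|\eta_t|\le C$ for $t\le\ell$, so the last error is $O(\ell n^{-1/10})$. Lemma~\ref{lem:local}(c) gives $\|U_t-U_\ell\|\le Cd^{-t/2}$, and hence $|\alpha_t-\alpha_\ell|\le Cd^{-t/2}$. It follows that
\[
|\eta_t|\le Cd^{-t/2},\qquad \sum_{s<\ell}\eta_s=-\alpha_\ell+O(d^{-\ell/2}).
\]
Thus $h^\ell=O(\lambda^{\ell/2})$ and $\sum_{s<\ell}\eta_sU_{\ell-1-s}=-\alpha_\ell U_\ell+O(\ell d^{-\ell/2})$. Substitute this and \eqref{eq:Bdec} into \eqref{eq:xt}. The multiples of $U_\ell$ cancel, which leaves $x^\ell=\lambda^\ell\alpha'V_\ell+O((\log n)^{C+1}\lambda^{\ell/2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonlin}]
Write $z^t=F^t(z)=(x^t,h^t)$.

(ii) By \eqref{eq:f}, the bound $|\tanh X-X|\le|X|^3$ and the degree bound, we have $\|F(z)-Lz\|_\infty\le CW^3\|z\|_\infty^3$ for every $z$. Apply Lemma~\ref{lem:crude} to the identity
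\[
F^\ell(z)-L^\ell z=\sum_{t<\ell}L^{\ell-1-t}\big(F(z^t)-Lz^t\big).
\]
Its right side has norm at most $C\ell W^3N^2(N^2\|z\|_\infty)^3\le N^9\|z\|_\infty^3$.

(i) By Lemma~\ref{lem:crude}, $\|z^t\|$ and $\|X^{t+1}\|$ are at most $N^{-18}$ for $t<\ell$. Call a node $u$ \emph{bad} if, for some $t<\ell$, either $|X_u^{t+1}|>N^{-3}$ or $|x^t_{w\to u}|>N^{-3}$ for some $w$. There are at most $2\ell nN^{-30}$ bad nodes. Let $\mathcal S$ be the set of directed edges with an endpoint within distance $\ell$ of a bad node. By Lemma~\ref{lem:local}(a), $|\mathcal S|\le nN^{-28}$.

Take a state $p$ with $\|p\|=1$. Write $p=p'+p''$, where $p'$ is the restriction of $p_x$ to $\mathcal S$ and $p''$ is the rest, including $p_h$.

\emph{The part on $\mathcal S$.} By Cauchy--Schwarz, $\|p'\|_1\le N^{-14}$. Apply \eqref{eq:Bdec} to $|p'|$. Since $\|U_\ell\|_\infty,\|V_\ell\|_\infty\le Wd^{\ell/2}$, its first two terms are $O(N^2\|p'\|_1)$. Hence $|\theta|^\ell\|B^\ell|p'|\|\le(\log n)^C\lambda^{\ell/2}$ after increasing $C$. By \eqref{eq:crude}, both $DF^\ell(z)p'$ and $L^\ell p'$ are $O((\log n)^C\lambda^{\ell/2})$.

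\emph{The part off $\mathcal S$.} Let $(q^t,g^t)=L^tp''$ for $t<\ell$. This state has norm at most $N^2$. If $e$ points to a bad node, then $(B^t|p''_x|)_e=0$ by the definition of $\mathcal S$, so $|q_e^t|\le N^2$ by \eqref{eq:crude}. The two components of $(DF(z^t)-L)(q^t,g^t)$ are
\[
B\big((f'(x^t)-\theta)\,q^t\big)\quad\text{and}\quad
-\frac{d\theta}n\sum_u\Big[\sech^2(X_u^{t+1})\Big(g^t+\sum_{w\in\partial u}f'(x^t_{w\to u})q^t_{w\to u}\Big)-\Big(g^t+\theta\sum_{w\in\partial u}q^t_{w\to u}\Big)\Big].
\]
At a node that is not bad, $|f'-\theta|$ on the incoming edges and $|\sech^2-1|$ are at most $N^{-6}$. The bad nodes and their incoming edges number $O(nN^{-28})$, and the entries there are at most $N^2$. Both components are therefore $O(W(N^{-6}+N^{-14})N^2)$, and together they have norm at most $N^{-3}$. Finally,
\[
\big(DF^\ell(z)-L^\ell\big)p''=\sum_{t<\ell}DF^{\ell-1-t}(z^{t+1})\big(DF(z^t)-L\big)L^tp''
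\]
has norm at most $\ell N^2N^{-3}\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:de}]
Choose $\gamma$ so small that
\begin{equation}\label{eq:gamma}
N^{100}\le n^{\kappa-1/2}\qquad\text{and}\qquad \ell+26\log_\lambda N\le R/2 .
\end{equation}

\emph{Step 1: the unstable direction.} By Lemma~\ref{lem:local}(c), $\ba$ and $\bb$ have bounded norms and $\ip{\bb}{\ba}=1+O(\delta)$. By Proposition~\ref{prop:lin}, $\lambda^{-\ell}L^\ell$ is thus within $O(\delta)$ of a rank-one projection of bounded norm. Its Riesz projection for the circle $|\zeta-1|=1/2$ gives a real decomposition
\[
L^\ell=\Lambda\,\hat\ba\otimes\hat\bb+Q,\qquad \ip{\hat\bb}{\hat\ba}=1,\qquad Q\hat\ba=0,\qquad Q^\top\hat\bb=0,
\]
where $\Lambda=\lambda^\ell(1+O(\delta))$, $\hat\ba=\ba+O(\delta)$, $\hat\bb=\bb+O(\delta)$ and $\|Q\|=O(\delta\lambda^\ell)$.

These objects depend only on $(G,\sigma)$, so they are independent of the initial state $z^0$. Let $s_0=\ip{\hat\bb}{z^0}=n^{-\kappa-1}\sum_e\hat\bb_e\xi_e$. We have $\|\bb\|^2\to1/(\lambda-1)$ and $\max_e|\hat\bb_e|/\sqrt n\le\|\bb\|_\infty/\sqrt n+O(\delta)\to0$. Lindeberg's theorem gives
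\begin{equation}\label{eq:clt}
n^{\kappa+1/2}s_0\ \Longrightarrow\ Z/\sqrt{\lambda-1}.
\end{equation}
In particular $|s_0|=n^{-\kappa-1/2+o(1)}$ w.h.p. Put $s_j=\Lambda^js_0$, and let $J$ be the first index with $|s_J|>N^{-25}$. Then $J\ge1$, $J$ is bounded by a constant, and $|s_J|\le N^{-24}$.

\emph{Step 2: the noise.} Let $\nu_0=z^0-s_0\hat\ba$ and $\nu_j=L^{j\ell}\nu_0$, so that $\nu_j=Q^jz^0$ for $j\ge1$. Given $(G,\sigma)$, each edge entry of $Q^jz^0$ is sub-Gaussian with scale $Cn^{-\kappa}\|Q\|^j$. Its $h$-entry is at most $\|Q\|^j\|z^0\|$. For $j=0$ we use $\|\hat\ba\|_\infty\le C\sqrt n$. A union bound shows that w.h.p., for all $j\le J$,
\begin{equation}\label{eq:noise}
\|\nu_j\|_\infty^2\le n^{-2\kappa+o(1)}\lambda^{j\ell}\le n^{1/2-\kappa+o(1)}|s_j|\le N^{-50}|s_j| .
\end{equation}

\emph{Step 3: the signal takes over.} Write $F^{j\ell}(z^0)=\nu_j+r_j$. We claim that $r_j=s_j\hat\ba+O(\delta|s_j|)$ for $j\le J$. This holds for $j=0$. If it holds for some $j<J$, then both $\nu_j$ and $\nu_j+r_j$ have norm at most $N^{-20}$. Proposition~\ref{prop:nonlin} gives
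\begin{align*}
r_{j+1}&=\big[F^\ell(\nu_j+r_j)-F^\ell(\nu_j)\big]+\big[F^\ell(\nu_j)-L^\ell\nu_j\big]\\
&=L^\ell r_j+O(\delta\lambda^\ell\|r_j\|)+O(N^9\|\nu_j\|_\infty^3).
\end{align*}
By \eqref{eq:noise}, the last term is $O(N^{-66}|s_j|)$. As $\|L^\ell\|\le C\lambda^\ell$, the claim follows for $j+1$ with a larger constant, and there are only boundedly many steps.

At $j=J$, \eqref{eq:noise} and $|s_J|>N^{-25}$ give $\|\nu_J\|=O(N^{-12}|s_J|)$. Hence
\begin{equation}\label{eq:true}
F^{J\ell}(z^0)=s_J\ba+O(\delta|s_J|).
\end{equation}
The states at times $0,\ell,\dots,J\ell$ have norm at most $N^{-20}$. By Lemma~\ref{lem:crude}, $\|m^t\|\le N^{-18}$ for all $t\le J\ell$.

\emph{Step 4: comparison with revealed labels.} Let $t_0=(J-1)\ell$, and let $\varepsilon$ be the point of the grid $n^{-1/20}\mathbb Z$ nearest to $s_J\lambda^{-\ell}$. Since $N\le n^{1/1000}$, we have $\varepsilon=s_J\lambda^{-\ell}(1+O(\delta))$. Then \eqref{eq:clt} gives (i), and Step 3 gives (ii).

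Define the comparison trajectory $w^k=F^k(\varepsilon\chi,0)$. We have $\ip{\bb}{(\chi,0)}=1+O(\delta)$, so Propositions~\ref{prop:lin} and~\ref{prop:nonlin}(ii) yield $w^\ell=s_J\ba+O(\delta|s_J|)$. Together with \eqref{eq:true}, this shows that the BP iterate $z^t$ satisfies
\[
\|z^{t_0+\ell}-w^\ell\|=O(\delta|s_J|).
\]

To carry this forward, we use a second and much shorter block length $\ell'=\lfloor\gamma'\log n\rfloor$, with $N'=K^{\ell'}$. Choose $\gamma'<\gamma$ and $c>0$ so small that
\begin{equation}\label{eq:gamma2}
K^{23\log_\lambda N'+c\log n}\le\lambda^{\ell/4}\qquad\text{and}\qquad c\log n<R/2 .
\end{equation}
By the two propositions for $\gamma'$, the map $F^{\ell'}$ is $C\lambda^{\ell'}$-Lipschitz on the ball of radius $(N')^{-20}$. It also fixes $0$. Let $I$ be the first $i$ with $|s_J|\lambda^{i\ell'}>(N')^{-22}$; this index is bounded by a constant. By induction on $i\le I$, after $i$ short blocks both trajectories have norm $O(|s_J|\lambda^{i\ell'})=O((N')^{-21})$, and their distance is $O(\delta|s_J|\lambda^{i\ell'})=O(\delta)$.

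Let $t_2=J\ell+I\ell'$. By \eqref{eq:clt}, w.h.p.\ $T_n-t_2\le23\log_\lambda N'$. So every time $t$ with $J\ell<t\le T_n+c\log n$ is at most $23\log_\lambda N'+c\log n$ steps after one of the times $J\ell+i\ell'$, $0\le i\le I$. By Lemma~\ref{lem:crude} and \eqref{eq:gamma2}, the marginals of the two trajectories at time $t$ differ in norm by $O(W^4\lambda^{\ell/4}\delta)=o(1)$. For $t_0<t\le J\ell$, the marginals of both trajectories are $o(1)$ in norm.

\emph{Step 5: passage to the tree.} By \eqref{eq:clt}, w.h.p.\ $T_n-J\ell\le26\log_\lambda N$. So by \eqref{eq:gamma} and \eqref{eq:gamma2}, all the times $k=t-t_0$ that we need satisfy $k<R$.

Let $\tilde x^k$ and $\tilde X^k$ be the messages and node fields obtained from $\varepsilon\chi$ when $h$ is kept at $0$. For fixed $\varepsilon$, the field $\tilde X_u^k$ is a function of the labeled $k$-neighborhood of $u$, and on the tree it equals $Y_k$. Apply Lemma~\ref{lem:local}(b), with a union bound over $k<R$ and the $O(n^{1/20})$ grid points in $[-1,1]$. Since $\E\tanh Y_k=0$, we get w.h.p., simultaneously for all these $k$ and $\varepsilon$,
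\[
\frac1n\sum_u\tanh\tilde X_u^k=O(n^{-1/8}),\qquad \frac1n\sum_u\varphi(\sigma_u\tanh\tilde X_u^k)=\E\varphi(M_k)+O(n^{-1/8}).
\]
The first estimate says that $F(\tilde x^k,0)=(\tilde x^{k+1},0)+O(n^{-1/8})$. By telescoping and Lemma~\ref{lem:crude}, the node fields of $w^k$ differ from $\tilde X^k$ by $O(RW^4K^Rn^{-1/8})=o(1)$. The second estimate and Step 4 now give (iii).
\end{proof}

We turn to the tree. Write $\bar y_k=\E y_k$. By \eqref{eq:rec}, $y_{k+1}$ is compound Poisson with jumps $\zeta=Jf(y_k)$, where $J$ now denotes a sign of mean $\theta$. Its $j$th cumulant is $d\,\E\zeta^j$. By \eqref{eq:f},
\begin{equation}\label{eq:mean}
|\zeta|\le|\theta||y_k|,\qquad |\bar y_{k+1}-\lambda\bar y_k|\le\lambda\,\E|y_k|^3/3 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Constants depend only on $\lambda$. Suppose that $|\bar y_j|\le2A_j$ for all $j\le k$. Since $\E y_{j+1}^2\le\bar y_{j+1}^2+\lambda\E y_j^2$, we get $\E y_j^2\le CA_j^2$ for $j\le k$.

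The cumulants $c_i$ of $y_{j+1}$ satisfy $c_2\le\lambda\E y_j^2$, $c_4\le\lambda\E y_j^4$ and $c_3^2\le c_2c_4$. In the expansion
\[
\E y_{j+1}^4=c_4+4c_3c_1+3c_2^2+6c_2c_1^2+c_1^4,
\]
use $4|c_3c_1|\le(\lambda-1)c_4+4c_2c_1^2/(\lambda-1)$. This gives $\E y_{j+1}^4\le\lambda^2\E y_j^4+CA_j^4$ for $j<k$, and so $\E y_j^4\le CA_j^4$ for $j\le k$.

Now \eqref{eq:mean} yields $|\bar y_{k+1}/A_{k+1}-1|\le C\sum_{j\le k}A_j^2\le C'A_k^2$. For small $A_*$ this closes the induction. The lemma follows from $|\tanh y-y|\le|y|^3$ and $|\tanh y|\le|y|$, after decreasing $A_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree} for large $d$]
Fix $\lambda>1$. Taking $d$ large makes $|\theta|=\sqrt{\lambda/d}$ small. Implied constants depend only on $\lambda$ unless indicated.

\emph{Step 1: Gaussian approximation.} Put $(\mu_k,v_k)=\lambda(\E M_k,\E M_k^2)$ and $q_k=\lambda\E M_k^*$. The jumps $\zeta=\artanh(J\theta M_k)$ satisfy $d\E\zeta=\mu_k+O(\theta^2)$, $d\E\zeta^2=v_k+O(\theta^2)$ and $d\E|\zeta|^3=O(|\theta|)$. The same holds for the starred variables. By Lindeberg replacement and \eqref{eq:nishimori}, for every fixed $\varphi$ with three bounded derivatives,
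\begin{equation}\label{eq:gauss}
\E\varphi(y_{k+1})=\E\varphi(\mu_k+\sqrt{v_k}Z)+O(|\theta|),\qquad
\E\varphi(y^*_{k+1})=\E\varphi(q_k+\sqrt{q_k}Z)+O(|\theta|).
\end{equation}
Define the Lipschitz map
\[
\mathcal G(\mu,v)=\lambda\big(\E\tanh(\mu+\sqrt vZ),\ \E\tanh^2(\mu+\sqrt vZ)\big),\qquad g(\mu)=\mathcal G_1(\mu,\mu).
\]
Then $(\mu_{k+1},v_{k+1})=\mathcal G(\mu_k,v_k)+O(|\theta|)$ and $q_{k+1}=g(q_k)+O(|\theta|)$, with $q_0=\lambda$.

The function $g$ is increasing, bounded and strictly concave, with $g(0)=0$ and $g'(0)=\lambda$ \citep[Lemma 6.1 and its proof]{dam2017}. So it has a unique positive fixed point $\mu_*$, which attracts $(0,\infty)$, and $g'(\mu_*)<1$. Given $\eta>0$, it follows that $|q_k-\mu_*|\le\eta$ for all $k\ge k(\eta)$, once $|\theta|$ is small enough.

Let $\Gamma=\mu_*+\sqrt{\mu_*}Z$ and $\psi=\sech^2$. For odd functions $\varphi$ we have $\E\varphi(\Gamma)=\E\varphi(\Gamma)\tanh\Gamma$. This identity and Gaussian integration by parts give
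\begin{equation}\label{eq:rates}
r_1:=\lambda\E(\psi+\psi')(\Gamma)=\frac{\E[\Gamma\tanh\Gamma\,\sech^2\Gamma]}{\E\tanh^2\Gamma}\in(0,1),\qquad
r_2:=\lambda\E\psi(\Gamma)^2=g'(\mu_*)<1 .
\end{equation}
Here $r_1<1$ because $x<\sinh x\cosh x$ for $x>0$.

\emph{Step 2: approach to the posterior.} We claim that for $\mu>0$ and $0\le v\le\mu$,
\begin{equation}\label{eq:inv}
\mathcal G_2(\mu,v)\le\mathcal G_1(\mu,v)\qquad\text{and}\qquad \mathcal G_1(\mu,v)\ge g(\mu).
\end{equation}
By continuity we may take $v>0$. For the first inequality, write $\tanh y-\tanh^2y=e^{-y}\tanh y\sech y$. The Gaussian density is $e^{\mu y/v}$ times an even function. Pairing $y$ with $-y$ turns the integrand into a positive multiple of $\tanh y\,\sinh((\mu/v-1)y)\ge0$. The second inequality holds because $\partial_v\mathcal G_1=-\lambda\E[(\tanh\cdot\sech^2)(\mu+\sqrt vZ)]\le0$ for $\mu>0$.

Choose $k_0$ with $A_*/\lambda<A_{k_0}\le A_*$. If $\varepsilon_0$ is small, then $k_0\ge k(\eta)$. By Lemma~\ref{lem:small}, $v_{k_0}\le\mu_{k_0}$ and $\mu_{k_0}\ge A_*/2$. Choose $j$ so that the $j$th iterate of $g$ maps $A_*/2$ above $\mu_*-\eta$, and put $k_1=k_0+j$. By \eqref{eq:inv},
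\[
\mu_{k_1}\ge\mu_*-\eta-O_j(|\theta|),\qquad v_{k_1}\le\mu_{k_1}+O_j(|\theta|).
\]
Let $\Delta_k=M_k^*-M_k$ and $\beta_k=\E\Delta_k^2$. By \eqref{eq:nishimori}, $\lambda\beta_k=q_k-2\mu_k+v_k$. Hence $\beta_{k_1}\le2\eta+O_j(|\theta|)\le3\eta$ for large $d$.

\emph{Step 3: contraction at fixed $d$.} The additive errors of \eqref{eq:gauss} do not vanish as $k\to\infty$, so we now need errors relative to $\beta_k$. Fix $k\ge k_1$. Write $\beta=\beta_k$ and $\alpha=\E\Delta_k=\E M_k^*\Delta_k$, where the second equality is \eqref{eq:nishimori}. Note that $\alpha^2\le\beta$.

The pair formed by $y^*=y^*_{k+1}$ and $D=y^*_{k+1}-y_{k+1}$ is compound Poisson, with jumps
\[
\zeta^*=J\artanh(\theta M_k^*),\qquad \pi=J\big(\artanh(\theta M_k^*)-\artanh(\theta M_k)\big)=J\theta\Delta_k(1+O(\theta^2)).
\]
The last factor does not depend on $J$. Thus $d\E\pi$ and $d\E\pi\zeta^*$ both equal $\lambda\alpha+O(\theta^2\sqrt\beta)$, and $d\E|\pi|(\zeta^*)^2=O(|\theta|\sqrt\beta)$. By Taylor's theorem, for every real $y$,
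\begin{equation}\label{eq:taylor}
d\,\E[\pi\,\varphi(y+\zeta^*)]=\lambda\alpha\,(\varphi+\varphi')(y)+O\big(|\theta|\sqrt\beta\,\|\varphi\|_{C^2}\big).
\end{equation}
Also $d\E\pi^2=\lambda\beta(1+O(\theta^2))$ and $|\pi|\le C|\theta|$. The cumulant formulas give $\E D^2=O(\beta)$ and $\E D^4=O(\beta^2+\theta^2\beta)$. Hence $\E|D|^3=O(\beta(\sqrt\beta+|\theta|))$.

Now $\Delta_{k+1}=\psi(y^*)D+O(D^2)$. By the Mecke formula for Poisson processes,
\begin{align*}
\E[\psi(y^*)D]&=d\,\E[\pi_1\psi(y^*+\zeta_1^*)],\\
\E[\psi^2(y^*)D^2]&=d\,\E[\pi_1^2\psi^2(y^*+\zeta_1^*)]+d^2\,\E[\pi_1\pi_2\,\psi^2(y^*+\zeta_1^*+\zeta_2^*)],
\end{align*}
where $(\pi_i,\zeta_i^*)$ are independent copies of the jump, independent of $y^*$. Two applications of \eqref{eq:taylor} show that the last term is $O(\alpha^2+\theta^2\beta)$. We evaluate the other terms using \eqref{eq:gauss}, \eqref{eq:rates} and \eqref{eq:taylor}. With $e=\eta+|\theta|+\sqrt\beta$ and $\alpha_{k+1}=\E\Delta_{k+1}$, this gives
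\[
\alpha_{k+1}=r_1\alpha+O(e\sqrt\beta),\qquad \beta_{k+1}\le r_2\beta+C\alpha^2+O(e\beta).
\]
Take $r$ with $\max(r_1^2,r_2)<r<1$, and then $H$ with $C+Hr_1^2\le Hr$. The quantity $\mathcal V_k=\beta_k+H\alpha_k^2$ satisfies $\mathcal V_{k+1}\le(r+O(e))\mathcal V_k$, and $\mathcal V_{k_1}\le3(1+H)\eta$. Choose $\eta$ small and then $d$ large. By induction, $\mathcal V_{k+1}\le\frac{1+r}2\mathcal V_k$ for all $k\ge k_1$. Since $A_{k_1}$ is bounded by a constant, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree} for large $\lambda$]
Let $\lambda\ge10$ and $\varepsilon\le1/100$.

\emph{Step 1: moment generating functions.} Put $C_k=\E\cosh(2y_k)-1$. We have $e^u-1-u\le2(\cosh u-1)$, and $\cosh2\zeta-1\le\theta^2(\cosh2y_k-1)$. With \eqref{eq:mean}, this gives
\begin{equation}\label{eq:mgf}
\log\E e^{\pm2y_{k+1}}\le\pm2\bar y_{k+1}+2\lambda C_k,\qquad |\bar y_{k+1}-\lambda\bar y_k|\le\lambda C_k .
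\end{equation}
We claim that $A_k\le1/100$ implies $C_k\le10A_k^2$ and $|\bar y_{k+1}/A_{k+1}-1|\le12A_k$. The first bound holds for $k=0$. If it holds up to $k$, the second follows by summing \eqref{eq:mgf}. If also $A_{k+1}\le1/100$, then $C_{k+1}\le\cosh(3A_{k+1})e^{2A_{k+1}^2}-1\le10A_{k+1}^2$. This proves the claim.

Let $k_0$ be the first index with $A:=A_{k_0}>1/100$. Then $\bar y_{k_0}\ge0.88A$ and ${\rm Var}\,y_{k_0}\le\lambda C_{k_0-1}/2\le5A^2/\lambda$. Also $\E e^{-2y_{k_0}}\le1$ by \eqref{eq:mgf}. By Chebyshev's inequality, $\mathbb P(y_{k_0}<A/2)\le35/\lambda$. Therefore, for large $\lambda$,
\begin{equation}\label{eq:entry}
\E(M_{k_0})_+\ge0.004,\qquad \E(e^{-y_{k_0}}-1)_+\le6/\sqrt\lambda .
\end{equation}

\emph{Step 2: an exact recursion.} For $|m|\le1$ and $|r|<1$, define
\[
\mathcal E(m,r)=\frac{1-mr}{\sqrt{1-r^2}},\qquad
\mathcal H(m,r)=\mathcal E(m,r)-\sqrt{1-m^2}=\int_r^m\frac{m-s}{(1-s^2)^{3/2}}\,ds .
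\]
Thus $\mathcal E(m,r)$ is the mean of $e^{-\sigma\artanh r}$ for a sign $\sigma$ of mean $m$. The integral shows that
\begin{equation}\label{eq:H}
\mathcal H(m,r)\ge(m-r)^2/2,\qquad \mathcal H(\theta m,\theta r)\le\theta^2\mathcal H(m,r).
\end{equation}
Let $\Psi_k=\E e^{-y_k}$ and $\Psi_k^*=\E e^{-y_k^*}$. Conditioning on the data gives $\Psi_k-\Psi_k^*=\E\mathcal H(M_k^*,M_k)$. We can compute $\E e^{-\zeta}$ by conditioning either on the label of the child or on its data. This gives
\begin{equation}\label{eq:Psi}
\log\Psi_{k+1}=-d\,\E[1-\mathcal E(\theta,\theta M_k)]=-d\,\E[1-\mathcal E(\theta M_k^*,\theta M_k)].
\end{equation}
The last formula also holds for $\Psi^*_{k+1}$, with $M_k^*$ in place of $M_k$. Therefore
\begin{equation}\label{eq:contract}
\Psi_{k+1}-\Psi_{k+1}^*=\Psi_{k+1}\big(1-e^{-d\,\E\mathcal H(\theta M_k^*,\theta M_k)}\big)\le\lambda\Psi_{k+1}(\Psi_k-\Psi_k^*).
\end{equation}

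\emph{Step 3: contraction.} We have
\[
1-\mathcal E(\theta,\theta r)=\theta^2\int_0^r\frac{1-s}{(1-\theta^2s^2)^{3/2}}\,ds .
\]
This is at least $\theta^2r/2$ for $r\ge0$, and at least $-\theta^2(e^{-\artanh r}-1)$ for $r<0$. By \eqref{eq:entry} and \eqref{eq:Psi}, $\Psi_{k_0+1}\le\exp(-0.002\lambda+6\sqrt\lambda)\le1/4$ for $\lambda\ge\lambda_0$.

Next, \eqref{eq:H} gives $\mathcal E(\theta,\theta r)\le1-\theta^2/2+\theta^2e^{-\artanh r}$. Hence $\Psi_{k+1}\le e^{-\lambda(1/2-\Psi_k)}$. By induction, $\Psi_k\le e^{-\lambda/4}\le1/(2\lambda)$ for all $k\ge k_0+2$. By \eqref{eq:contract}, the difference $\Psi_k-\Psi_k^*$ is at least halved at every step after $k_0+1$. By \eqref{eq:H}, it is at least $\E(M_k-M_k^*)^2/2$.
\end{proof}

We can now prove the two main results.

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
Take $A_*$ and $C$ from Lemma~\ref{lem:small}, and put $c_*=A_*^2/(8\lambda^2)$. In Theorem~\ref{thm:de}, write $A(t)=|\varepsilon|\lambda^{t-t_0}$. By part (i), the time $t_*$ at which $A_*/\lambda<A(t_*)\le A_*$ equals $T_n$ up to a term bounded in probability.

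By part (iii) and Lemma~\ref{lem:small}, $\|m^{t_*}\|^2\ge A(t_*)^2/4-o(1)>c_*$ w.h.p. So $\tau\le t_*$. By part (ii), $\tau>t_0$ w.h.p. Part (iii) and the lemma then give $CA(\tau)^2\ge c_*-o(1)$. Thus $t_*-\tau$ is bounded, and the absolute overlap at time $\tau$ is at least $A(\tau)/2-o(1)\ge\frac13\sqrt{c_*/C}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Let $S$ be the sign of $\varepsilon$ in Theorem~\ref{thm:de}. For $t\ge T_n+\omega_n$, part (i) shows that $|\varepsilon|\lambda^{t-t_0}\to\infty$ and $t-t_0\to\infty$ in probability, uniformly in $t$. By Theorem~\ref{thm:tree} and the convergence $M_k^*\to M_\infty^*$, we get $\E\varphi(SM_{t-t_0})\to\E\varphi(M_\infty^*)$ in the same sense. Apply Theorem~\ref{thm:de}(iii) to $\varphi(\cdot)$ and $\varphi(-\,\cdot)$ to finish the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Abbe(2018)]{abbe2018}
E.~Abbe. Community detection and stochastic block models: recent developments. \emph{Journal of Machine Learning Research}, 18(177):1--86, 2018.

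\bibitem[Abbe et~al.(2021)]{acgp2021}
E.~Abbe, E.~Cornacchia, Y.~Gu, and Y.~Polyanskiy. Stochastic block model entropy and broadcasting on trees with survey. In \emph{Conference on Learning Theory}, 2021.

\bibitem[Abbe and Sandon(2018)]{abbesandon2018}
E.~Abbe and C.~Sandon. Proof of the achievability conjectures for the general stochastic block model. \emph{Communications on Pure and Applied Mathematics}, 71(7):1334--1406, 2018.

\bibitem[Bordenave et~al.(2018)]{blm2018}
C.~Bordenave, M.~Lelarge, and L.~Massouli\'e. Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs. \emph{Annals of Probability}, 46(1):1--71, 2018. arXiv:1501.06087.

\bibitem[Cai et~al.(2016)]{cai2016}
T.~T. Cai, T.~Liang, and A.~Rakhlin. Inference via message passing on partially labeled stochastic block models. arXiv:1603.06923, 2016.

\bibitem[Coja-Oghlan et~al.(2009)]{coja2009}
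A.~Coja-Oghlan, E.~Mossel, and D.~Vilenchik. A spectral approach to analysing belief propagation for 3-colouring. \emph{Combinatorics, Probability and Computing}, 18(6):881--912, 2009.

\bibitem[Decelle et~al.(2011)]{decelle2011}
A.~Decelle, F.~Krzakala, C.~Moore, and L.~Zdeborov\'a. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. \emph{Physical Review E}, 84:066106, 2011.

\bibitem[Deshpande et~al.(2017)]{dam2017}
Y.~Deshpande, E.~Abbe, and A.~Montanari. Asymptotic mutual information for the balanced binary stochastic block model. \emph{Information and Inference}, 6(2):125--170, 2017.

\bibitem[Dong and McKenzie(2026)]{dong2026}
D.~Dong and T.~McKenzie. Bethe Hessian recovery through the Kesten--Stigum regime. arXiv:2610.41802, 2026.

\bibitem[Hopkins et~al.(2026)]{hopkins2026}
S.~B. Hopkins, Y.~Hua, S.~Mohanty, A.~Rajaraman, and D.~Steurer. Optimal robust community detection. arXiv:2611.25157, 2026.

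\bibitem[Krzakala et~al.(2013)]{krzakala2013}
F.~Krzakala, C.~Moore, E.~Mossel, J.~Neeman, A.~Sly, L.~Zdeborov\'a, and P.~Zhang. Spectral redemption in clustering sparse networks. \emph{Proceedings of the National Academy of Sciences}, 110(52):20935--20940, 2013.

\bibitem[Li et~al.(2023)]{li2023}
G.~Li, W.~Fan, and Y.~Wei. Approximate message passing from random initialization with applications to $\mathbb Z_2$ synchronization. \emph{Proceedings of the National Academy of Sciences}, 120(31), 2023.

\bibitem[Massouli\'e(2014)]{massoulie2014}
L.~Massouli\'e. Community detection thresholds and the weak Ramanujan property. In \emph{ACM Symposium on Theory of Computing}, pages 694--703, 2014.

\bibitem[Mossel et~al.(2015)]{mns2015}
E.~Mossel, J.~Neeman, and A.~Sly. Reconstruction and estimation in the planted partition model. \emph{Probability Theory and Related Fields}, 162:431--461, 2015.

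\bibitem[Mossel et~al.(2016)]{mns2016}
E.~Mossel, J.~Neeman, and A.~Sly. Belief propagation, robust reconstruction and optimal recovery of block models. \emph{Annals of Applied Probability}, 26(4):2211--2256, 2016.

\bibitem[Mossel et~al.(2018)]{mns2018}
E.~Mossel, J.~Neeman, and A.~Sly. A proof of the block model threshold conjecture. \emph{Combinatorica}, 38(3):665--708, 2018.

\bibitem[Mossel and Xu(2016)]{mosselxu2016}
E.~Mossel and J.~Xu. Local algorithms for block models with side information. In \emph{Innovations in Theoretical Computer Science}, 2016.

\bibitem[Yu and Polyanskiy(2024)]{yu2024}
Q.~Yu and Y.~Polyanskiy. Ising model on locally tree-like graphs: uniqueness of solutions to cavity equations. \emph{IEEE Transactions on Information Theory}, 70(3), 2024.

\end{thebibliography}

\end{document}
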